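# Borel's dominance theorem for Cremona groups and the simplicity of the ind-group SAut(𝔸ⁿ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $k$ be an infinite field and $n\ge2$. Let $G$ be the Cremona group $\mathrm{Bir}(\mathbb P^n_k)$ or the group $\mathrm{SAut}(\mathbb A^n_k)$ of polynomial automorphisms of Jacobian one. We prove that every non-trivial word map on $G$ is dominant, which answers a question of Bandman–Garion–Kunyavskiĭ and Gordeev–Kunyavskiĭ–Plotkin. We also prove that the product of any two non-trivial conjugacy classes of $G$ is dense. In particular $\mathrm{SAut}(\mathbb A^n_k)$ is simple as an ind-group, as Shafarevich asserted in 1981; this was known only for $n=2$. Both results follow from a necessary and sufficient condition for a system of words with constants to be dominant.

## 1. Introduction

Throughout, $k$ is an infinite field of any characteristic, $n\ge 2$, and $G$ is one of two groups:

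- **(S)** $G=\mathrm{SAut}(\mathbb A^n_k)$, the polynomial automorphisms with Jacobian determinant $1$;
- **(B)** $G=\mathrm{Bir}(\mathbb P^n_k)=\mathrm{Bir}(\mathbb A^n_k)$.

Let $A$ be a $k$-variety. In case (S), a *morphism* $A\to G$ is an $A$-automorphism of $A\times\mathbb A^n$ of Jacobian $1$. In case (B), it is a birational $A$-map of $A\times \mathbb A^n$ that induces an isomorphism between two open subsets surjecting onto $A$. A morphism $A\to G^m$ is an $m$-tuple of morphisms.

A subset of $G^m$ is *Zariski closed* if its preimage in $A(k)$ under every morphism is closed. For $m=1$ this gives the ind-topology in case (S) and the Demazure–Serre topology in case (B); see [Bl24, §2] and [BZ, §2]. A map is *dominant* if its image is dense.

There is also a finer *Euclidean* topology. It is defined in case (S) when $k$ has a non-trivial absolute value [AFY], and in case (B) when $k$ is a local field [BF]. Morphisms are continuous for it. This is clear in case (S), and is proved in [BZ, §2.4] in case (B).

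### Previous results

**Word maps.** Borel [Bo] proved that every non-trivial word map on a connected semisimple algebraic group is dominant. The surveys [BGK, Problem 7.11] and [GKP, Question 3.11] ask whether this holds for $\mathrm{Bir}(\mathbb P^2)$. Motivated by that question, Autissier, Furter and Yasinsky [AFY] proved that positive words are dominant on the monoid $\mathrm{End}(\mathbb A^1)$. To my knowledge, the question for Cremona groups was open even for squares and commutators.

**Closed normal subgroups.** Cremona groups are topologically simple, by Blanc [Bl10] and Blanc–Zimmermann [BZ]. Shafarevich [Sh, Theorem 5] asserted that $\mathrm{SAut}(\mathbb A^n)$ is simple as an ind-group. His proof uses a Lie correspondence that Furter and Kraft [FK] showed to be false. Blanc [Bl24], using work of Lewis [Le], proved that a non-trivial closed normal subgroup contains all tame automorphisms of Jacobian $1$. This settles $n=2$. He describes the general case as the main question in this context, and leaves it open.

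### New results

Let $F_r$ be the free group on $X_1,\dots,X_r$.

**Theorem A.** *For every $w\in F_r\setminus\{1\}$, the word map $G^r\to G$ is dominant.*

**Theorem B.** *The product of any two non-trivial conjugacy classes of $G$ is dense. In particular, $\mathrm{SAut}(\mathbb A^n_k)$ has no closed normal subgroup other than $\{1\}$ and itself.*

Both theorems hold in the Zariski topology, and in the Euclidean topology when it is defined.

More generally, let $w_1,\dots,w_m\in G*F_r$ be words with constants. They define a map $\mathbf w\colon G^r\to G^m$. Writing $Y_1,\dots,Y_m$ for the generators of $F_m$, they also define a homomorphism
$$\iota\colon G*F_m\to G*F_r,\qquad \iota|_G=\mathrm{id},\quad \iota(Y_i)=w_i .$$
Call $w_1,\dots,w_m$ *independent* if $\iota$ sends elements that are not conjugate into $G$ to elements that are not conjugate into $G$.

**Theorem C.** *The following are equivalent.*

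1. *The words $w_1,\dots,w_m$ are independent.*
2. *For every $g\in G^m$ there are an open neighbourhood $U$ of $0$ in $\mathbb A^1_k$ and a morphism $f\colon U\setminus\{0\}\to G^r$ such that $\mathbf w\circ f$ extends to a morphism $U\to G^m$ with value $g$ at $0$.*
3. *The map $\mathbf w$ is Zariski dominant.*

*Words without constants are independent if and only if they freely generate a free subgroup of $F_r$. A single word with constants is independent if and only if it is not of the form $ucu^{-1}b$ with $u\in G*F_r$ and $b,c\in G$.*

Condition (2) also gives Euclidean dominance. As an example, the words $X_1^iX_2X_1^{-i}$, $1\le i\le m$, define a dominant map $G^2\to G^m$ for every $m$. Section 6 treats $\mathrm{Aut}(\mathbb A^n)$ and extends the theorem of [AFY] to $\mathrm{End}(\mathbb A^n)$.

### Method

We view a map defined over $k(t)$ as a parametrisation of a $t$-adic polydisc. We show that suitably separated polydiscs can be moved independently, with prescribed reductions modulo $t$ (Theorem 3.4). We then place polydiscs on a Schreier graph and let the variables follow its edges.

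Distant discs are already used in [AFY]. Theorem 3.4 is a non-archimedean analogue of the approximation theorems of Andersén–Lempert [AL] and Forstnerič–Rosay [FR]. The Schreier graph argument adapts a standard one for highly transitive permutation groups.

The main difficulty is the lack of usable generators of $G$ for $n\ge3$. In case (B) one can linearise a map by zooming in at a general point, as in [Bl10, BZ]. In case (S) this is not allowed, because zooming changes volume. Proposition 2.1 provides a volume-preserving substitute.

The proofs are self-contained, apart from standard facts and Xie's semicontinuity theorem [Xie]. The latter is used only for (3)⇒(1), so Theorems A and B do not depend on it.

## 2. A volume-preserving degeneration to the identity

Write $x=(x_1,\dots,x_n)$. Products of maps are compositions.

An automorphism of $\mathbb A^n$ over a ring is *elementary* if it replaces one variable $x_i$ by $\lambda x_i+P$, where $\lambda$ is a unit and $P$ is a polynomial in the other variables. It is *tame* if it is a product of elementary automorphisms. Permutations of the variables are tame, and so are all affine automorphisms over a field.

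Let $L$ be an infinite field and $\Lambda=L[s,s^{-1}]$. Let $\operatorname{ord}$ denote the order in $s$ on $\Lambda[x]$. In this section, $P\equiv Q$ means $P-Q\in sL[s,x]$; for maps it is meant componentwise.

**Proposition 2.1.** *Let $h\in\mathrm{SAut}(\mathbb A^n_L)$ and $a\in L^n$. There are an affine automorphism $\sigma$ and a tame automorphism $\theta$, both over $\Lambda$ and of Jacobian $1$, and an integer $D\ge1$, such that*
$$\theta h\sigma\equiv x\qquad\text{and}\qquad s^D\sigma\equiv a .$$

*Proof.* A *box* is a map
$$\beta=(b_1+s^{-\rho_1}x_1,\dots,b_n+s^{-\rho_n}x_n),\qquad b_j\in\Lambda,\quad \rho_j\in\mathbb Z_{\ge1},$$
such that $s^D\beta\equiv a$ for some $D\ge1$. For example, $s^{-2}a+s^{-1}x$ is a box.

Call $y=(y_1,\dots,y_n)$ *admissible* if $y=\theta h\beta$ with $\theta$ tame over $\Lambda$ and $\beta$ a box. No condition is imposed on Jacobians yet. The following operations preserve admissibility:

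- composing on the left with a tame automorphism;
- substituting $s\mapsto s^N$ with $N\ge1$, which multiplies each $\rho_j$ by $N$;
- substituting $x_j\mapsto u_j+s^{\mu_j}x_j$ for all $j$, where $u_j\in L$ and $0\le\mu_j<\rho_j$.

Let $\mathcal Q=\{1\}$ in characteristic $0$, and $\mathcal Q=\{1,p,p^2,\dots\}$ in characteristic $p>0$. Say that $y$ has *type* $q\in(\mathcal Q\cup\{\infty\})^n$ if $y_j\equiv x_j^{q_j}$ whenever $q_j<\infty$. Every admissible map has type $(\infty,\dots,\infty)$.

Suppose that an admissible $y$ has type $q$, with $q_i=\infty$ for some $i$. In Steps 1–3 we construct an admissible map whose type is obtained from $q$ by strictly decreasing one entry. Put
$$J=\{j:q_j<\infty\},\qquad y_J=(y_j)_{j\in J},\qquad B=L[x_j^{q_j}:j\in J].$$

*Step 1: subtracting.* Let $P$ be a polynomial over $\Lambda$. Replacing $y_i$ by $y_i-P(y_J)$ does not change the Jacobian. Differentiation in $x$ does not decrease $\operatorname{ord}$, so
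$$\operatorname{ord}\bigl(y_i-P(y_J)\bigr)+\sum_{j\ne i}\operatorname{ord}y_j\le\operatorname{ord}\operatorname{Jac}(y)<\infty .$$
We can therefore choose $P$ to maximise $\operatorname{ord}(y_i-P(y_J))$. Replace $y_i$ by $y_i-P(y_J)$, multiplied by the power of $s$ that makes its order $0$.

Now $y_i\equiv R$ for some $R\in L[x]$. We have $R\notin B$, since otherwise subtracting a further polynomial in $y_J$ would increase the order.

*Step 2: translating.* Write $R=\sum c_\gamma x^\gamma$ in multi-index notation. The coefficient of $x^\alpha$ in $R(u+x)$ is $\sum_\gamma c_\gamma\binom\gamma\alpha u^{\gamma-\alpha}$. Since $L$ is infinite, we can choose $u\in L^n$ so that
$$x^\alpha\text{ occurs in }R(u+x)\iff c_\gamma\tbinom\gamma\alpha\ne0\text{ in }L\text{ for some }\gamma .$$
Let $E$ be the set of monomials that occur in $R(u+x)$ and do not lie in $B$. It is non-empty because $R\notin B$.

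We claim that every $x^\alpha\in E$ is divisible by a monomial $x_l^{q'}\in E$ with $q'\in\mathcal Q$ and $q'<q_l$. Choose $l$ with $x_l^{\alpha_l}\notin B$, and let $q'$ be the largest element of $\mathcal Q$ dividing $\alpha_l$. Then $q'<q_l$, so $x_l^{q'}\notin B$.

Choose $\gamma$ with $c_\gamma\binom\gamma\alpha\neq0$. Then $\binom{\gamma_l}{q'}\ne0$ in $L$. This is clear in characteristic $0$. In characteristic $p$ it follows from Lucas's theorem: the base-$p$ digit of $\alpha_l$ at the place $q'$ is non-zero, hence so is that of $\gamma_l$. Thus $x_l^{q'}\in E$, which proves the claim.

Substitute $x\mapsto u+x$ in $y$. For $j\in J$ we get $y_j\equiv x_j^{q_j}+u_j^{q_j}$, and we subtract the constant $u_j^{q_j}$. Then subtract from $y_i$ a polynomial in $y_J$ with coefficients in $L$, so that the monomials of $y_i$ modulo $s$ are exactly those of $E$.

*Step 3: rescaling.* Choose positive integer weights $\mu_1,\dots,\mu_n$ for the variables that give distinct weights to the monomials of $E$. By the claim, the monomial of least weight is some $x_l^{q'}$ with $q'\in\mathcal Q$ and $q'<q_l$.

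Substitute $s\mapsto s^N$, and then $x_j\mapsto s^{\mu_j}x_j$. For large $N$ the result is admissible, and
$$s^{-\mu_jq_j}y_j\equiv x_j^{q_j}\quad(j\in J),\qquad s^{-\mu_lq'}y_i\equiv c\,x_l^{q'}\quad\text{with }c\in L^* .$$
Rescale these components, and interchange $y_i$ and $y_l$ if $i\ne l$. The new map has the type obtained from $q$ by replacing $q_l$ with $q'$, as required.

*Step 4: the final type.* Each entry can decrease only finitely often. So we reach an admissible $y=\theta h\beta$ with $y\equiv(x_1^{q_1},\dots,x_n^{q_n})$ and all $q_j$ finite.

Since $y$ is an automorphism over $\Lambda$, we can write $x_j=s^eP(y)$, where $P$ has coefficients in $L[s]$ and non-zero reduction $\bar P$ modulo $s$. Then $P(y)\equiv\bar P(x_1^{q_1},\dots,x_n^{q_n})\neq0$. Hence $e=0$ and $x_j\in L[x_1^{q_1},\dots,x_n^{q_n}]$. This forces $q_j=1$ for every $j$, so $y\equiv x$.

*Step 5: correcting the volume.* After substituting $s\mapsto s^n$, the number $\mu=(\rho_1+\dots+\rho_n)/n$ is a positive integer. Put $\sigma(x)=\beta(s^\mu x)$. Then $\operatorname{Jac}\sigma=1$, and $s^D\sigma\equiv a$ for some $D\ge1$.

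Since $y\equiv x$, we have
$$s^{-\mu}\bigl(y(s^\mu x)-y(0)\bigr)\equiv x .$$
The left side is $\theta'h\sigma$ with $\theta'$ tame. Its Jacobian equals $\operatorname{Jac}\theta'$, which is therefore a unit of $\Lambda$ congruent to $1$ modulo $s$. The units of $\Lambda$ are monomials, so $\operatorname{Jac}\theta'=1$. ∎

**Remark 2.2.** Together with Blanc's theorem, this already proves the simplicity of $\mathrm{SAut}(\mathbb A^n_k)$. Take $L=k$. A non-trivial closed normal subgroup contains the tame elements, so it contains $(h^{-1}\theta h)\sigma$ for every value $s\in k^*$. This family tends to $h^{-1}$ as $s\to0$. The proof in Section 5 does not use Blanc's theorem.

## 3. A gluing theorem

Let $K=k(t)$. Let $\mathcal G$ be $\mathrm{SAut}(\mathbb A^n_K)$ in case (S) and $\mathrm{Bir}(\mathbb A^n_K)$ in case (B). We view $\mathcal G$ as a subset of $K(x)^n$.

Let $\mathcal T\subset\mathcal G$ be the subgroup of tame polynomial automorphisms. It is generated by the elementary maps that lie in $\mathcal G$. In case (S), this holds because the group generated by the elementary maps with $\lambda=1$ contains $\mathrm{SL}_n(K)$ and is normalised by the diagonal matrices.

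Let $v$ be the order of vanishing along $t=0$ on $K(x)=k(t,x)$. Convergence in $K(x)$ refers to $v$. From now on, $P\equiv Q$ means $v(P-Q)>0$. Put
$$\mathcal G_1=\{h\in\mathcal G: h\equiv x\}.$$
If $h\in\mathcal G_1$, then $P\circ h\equiv P$ for all $P\in k[t,x]$. So $\mathcal G_1$ consists exactly of the elements that preserve $v$ and act trivially on its residue field $k(x)$. It is therefore a subgroup. It is normalised by $G$, since $G$ preserves $v$.

Write $\phi\sim\psi$ if $\phi^{-1}\psi\in\mathcal G_1$. This equivalence relation is preserved by left multiplication by $\mathcal G$ and by right multiplication by $G$.

**Lemma 3.1.**

(a) *If $\phi_N\to\phi$ in $\mathcal G$, then $\phi_N\sim\phi$ for large $N$.*

(b) *If $h\in\mathcal G$ and $h\sim g\in G$, then $h$ defines a morphism $U\to G$ on an open neighbourhood of $0$ in $\mathbb A^1_k$, with value $g$ at $0$.*

*Proof.* (a) The components of $\phi$ are algebraically independent over $K$. So the denominators of $\phi^{-1}$ do not vanish at the point $\phi\in K(x)^n$. By continuity, $\phi^{-1}\phi_N\to x$.

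(b) The map $h$ preserves $v$ and induces $g$ on the residue field. In case (S), the coefficients of $h$ and $h^{-1}$ are thus regular at $t=0$.

In case (B), the map $(t,x)\mapsto(t,h(x))$ induces an automorphism of the local ring of $\mathbb A^1\times\mathbb A^n$ at the generic point of $\{t=0\}$. So it is an isomorphism between two open sets that meet $\{t=0\}$. Take for $U$ their common projection to $\mathbb A^1$. ∎

### Separation

A *coordinate* is the first component of an element of $\mathcal G$. Every non-zero linear form is a coordinate.

Let $\Phi,\Psi$ be finite non-empty tuples of elements of $\mathcal G$. A coordinate $z$ *separates* $\Phi$ from $\Psi$ if there is $\chi$, in $K[T]$ in case (S) and in $K(T)$ in case (B), such that
$$\chi(z\circ\phi)\equiv1\quad(\phi\in\Phi),\qquad \chi(z\circ\psi)\equiv0\quad(\psi\in\Psi).$$
We say that $\Phi$ and $\Psi$ are *apart* if some coordinate separates them. The following properties are immediate.

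- Separation is symmetric: replace $\chi$ by $1-\chi$.
- It is unchanged if individual entries are multiplied on the right by elements of $G$ or of $\mathcal G_1$.
- If $z$ separates $\Phi$ from $\Psi$ and $f\in\mathcal G$, then the coordinate $z\circ f^{-1}$ separates $f\Phi$ from $f\Psi$.
- The functions $\chi_M=1-(1-\chi^M)^M$ satisfy
$$v\bigl(\chi_M(z\circ\phi)-1\bigr)\ge M,\qquad v\bigl(\chi_M(z\circ\psi)\bigr)\ge M. \tag{3.1}$$

Let $\tau_N$ be the translation by $t^{-N}(1,\dots,1)$. For fixed $\Phi,\Psi$ and large $N$, each $x_j$ separates $\tau_N\Phi$ from $\Psi$, with $\chi=t^NT$.

Write $(\Phi,\Psi)\approx(\Phi',\Psi')$ if a single $f\in\mathcal G$ satisfies $f\Phi\sim\Phi'$ and $f\Psi\sim\Psi'$ entry by entry. This is an equivalence relation.

**Lemma 3.2.** *Let $\theta\in\mathcal T$. If $x_1$ separates $\Phi$ from $\Psi$, and also $\theta\Phi$ from $\Psi$, then $(\Phi,\Psi)\approx(\theta\Phi,\Psi)$.*

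*Proof.* We first establish a basic move. Suppose that $x_j$ separates $\Phi$ from $\Psi$ by means of $\chi$. Let $e\in\mathcal G$ be an elementary map $x_i\mapsto\lambda x_i+P$ with $i\ne j$. Let $e_M$ be the map that changes only $x_i$, by
$$x_i\mapsto x_i+\chi_M(x_j)\bigl((\lambda-1)x_i+P\bigr).$$
Then $e_M\in\mathcal G$. Indeed, in case (S) we have $\lambda=1$ and $\chi_M$ is a polynomial. In case (B), the coefficient $1+(\lambda-1)\chi_M(x_j)$ of $x_i$ is non-zero because $\chi_M$ is non-constant.

By (3.1), $e_M\phi\to e\phi$ for $\phi\in\Phi$, and $e_M\psi\to\psi$ for $\psi\in\Psi$. Lemma 3.1(a) gives $(\Phi,\Psi)\approx(e\Phi,\Psi)$.

Now assume that $x_1$ separates $\Phi$ from $\Psi$, and let $N$ be large. Apply the basic move with $j=1$ to add $t^{-N}$ successively to the components $2,\dots,n$ of the entries of $\Phi$. The resulting tuple is separated from $\Psi$ by $x_2$, so we can also add $t^{-N}$ to the first component. Thus $(\Phi,\Psi)\approx(\tau_N\Phi,\Psi)$.

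Write $\theta=e_d\cdots e_1$ with elementary $e_l\in\mathcal G$. For large $N$, every $x_j$ separates every $\tau_Ne_l\cdots e_1\Phi$, $0\le l\le d$, from $\Psi$. Apply the basic move successively to the elementary maps $\tau_Ne_l\tau_N^{-1}$. This gives
$$(\Phi,\Psi)\approx(\tau_N\theta\Phi,\Psi).$$
The previous paragraph, applied to $\theta\Phi$, gives $(\theta\Phi,\Psi)\approx(\tau_N\theta\Phi,\Psi)$ for large $N$. ∎

**Lemma 3.3.** *For any $h\in\mathcal G$ and any $\Phi,\Psi$, there are $\sigma,\theta\in\mathcal T$ such that:*

- *$h\sigma\Psi\sim\theta\Psi$;*
- *$x_1$ separates $\Phi$ from $\sigma\Psi$, and $h\Phi$ from $h\sigma\Psi$.*

*Proof.* Let $h_1$ be the first component of $h$. We construct $\sigma_N,\theta_N\in\mathcal T$ with two properties. First, $\theta_Nh\sigma_N\psi\to\psi$ for $\psi\in\Psi$. Second, for large $N$, each $P\in\{x_1,h_1\}$ separates $\sigma_N\Psi$ from $\Phi$. By Lemma 3.1(a), we may then take $\sigma=\sigma_N$ and $\theta=\theta_N^{-1}$ with $N$ large.

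*Case (S).* Write $P^+$ for the homogeneous part of highest degree of a polynomial $P$. Choose $a\in K^n$ with $P^+(a)\ne0$ for both $P$. Apply Proposition 2.1 over $L=K$, and substitute $s=t^N$. This gives $\sigma_N,\theta_N\in\mathcal T$ with
$$\theta_Nh\sigma_N\psi\to\psi,\qquad t^{ND}\sigma_N\psi\to a .$$
Let $d=\deg P$. Then $t^{NDd}P(\sigma_N\psi)\to P^+(a)$, whereas $t^{NDd}P(\phi)\to0$ for $\phi\in\Phi$. So $\chi=t^{NDd}\,T/P^+(a)$ gives the separation.

*Case (B).* Choose $a\in K^n$ at which $h$ is regular with invertible differential $A$. Put
$$\sigma_N(x)=a+t^Nx,\qquad\theta_N(x)=t^{-N}A^{-1}\bigl(x-h(a)\bigr).$$
The first-order expansion of $h$ at $a$ gives $\theta_Nh\sigma_N\psi\to\psi$.

Fix $M>v(P(\phi)-P(a))$ for all $\phi\in\Phi$, and put
$$\chi=\frac{t^M}{T-P(a)+t^M}.$$
Then $\chi(P(\phi))\equiv0$. Since $P(\sigma_N\psi)\to P(a)$, we also have $\chi(P(\sigma_N\psi))\to1$. ∎

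**Theorem 3.4 (gluing).** *Let $h\in\mathcal G$. Suppose that $\Phi,\Psi$ are apart and that $h\Phi,\Psi$ are apart. Then there is $f\in\mathcal G$ with $f\Phi\sim h\Phi$ and $f\Psi\sim\Psi$.*

*Proof.* First suppose that $x_1$ separates both pairs. Take $\sigma,\theta$ from Lemma 3.3. Then
$$(\Phi,\Psi)\approx(\Phi,\sigma\Psi)\approx(h\Phi,\theta\Psi)\approx(h\Phi,\Psi).$$
The middle step is left multiplication by $h$. The outer steps are Lemma 3.2, with the roles of the two tuples interchanged.

In general, choose $u,u'\in\mathcal G$ such that $x_1$ separates $u\Phi$ from $u\Psi$, and $u'h\Phi$ from $u'\Psi$. For large $N$, $x_1$ also separates $\tau_N\Phi$ from $u\Psi$ and from $u'\Psi$. Three applications of the first case give
$$(u\Phi,u\Psi)\approx(\tau_N\Phi,u\Psi)\approx(\tau_N\Phi,u'\Psi)\approx(u'h\Phi,u'\Psi).$$
Hence $(\Phi,\Psi)\approx(h\Phi,\Psi)$. ∎

Call a tuple *separated* if each entry is apart from the tuple of all the other entries. Tuples of length at most one count as separated. Subtuples of a separated tuple are separated.

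**Corollary 3.5.** *If $(\alpha_1,\dots,\alpha_d)$ and $(\beta_1,\dots,\beta_d)$ are separated, there is $f\in\mathcal G$ with $f\alpha_i\sim\beta_i$ for all $i$.*

*Proof.* The case $d\le1$ is clear. By induction, after multiplying the first tuple on the left, we may assume that $\alpha_i\sim\beta_i$ for $i\ge2$. Apply Theorem 3.4 with $\Phi=(\alpha_1)$, $\Psi=(\alpha_2,\dots,\alpha_d)$ and $h=\beta_1\alpha_1^{-1}$. ∎

## 4. Existence of separated tuples

**Lemma 4.1.** *Let $C\subset G$ be finite and non-empty, and let $q\ge1$. There are $\phi_1,\dots,\phi_q\in\mathcal G$ such that the tuple consisting of the identity $1$ and all $c\phi_j$, for $c\in C$ and $1\le j\le q$, is separated.*

*Proof.* Put $C'=C\cup C^{-1}C$. Since $k$ is infinite, there is a non-zero linear form $\ell$ over $k$ such that the functions $\ell_c=\ell\circ c$, $c\in C'$, are pairwise distinct. They are all non-constant.

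*Case (B).* Choose $a_1,\dots,a_q\in k^n$ such that the values $\ell_c(a_j)$ are defined and pairwise distinct. Put $\phi_j=a_j+tx$.

Each entry $\psi$ of the tuple defines a valuation $\chi\mapsto v(\chi(\ell\circ\psi))$ on $K(T)$. The polynomial $T-\ell_c(a_j)$ has positive value for $\psi=c\phi_j$, and value $0$ for every other entry. So these valuations are pairwise inequivalent. By the weak approximation theorem, $\ell$ separates each entry from the others.

*Case (S).* Call $P\in K[x]$ *large* if $t^DP\equiv b$ for some $D\ge1$ and $b\in k^*$. We use the following criterion.

> Let $y\in K\ell+K$. If $v(y\circ\phi)\ge0$, and $y\circ\psi$ is large for every $\psi\in\Psi$, then $\ell$ separates $\phi$ from $\Psi$.

To prove it, list $\Psi$ as $\psi_1,\psi_2,\dots$, with $t^{D_i}(y\circ\psi_i)\equiv b_i\in k^*$ and $1\le D_1\le D_2\le\cdots$. Consider the following polynomial in $\ell$:
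$$\prod_i\bigl(1-b_i^{-1}t^{D_i}y\bigr)^{M_i}.$$
At $\phi$, each factor is $\equiv1$. At $\psi_i$, the $i$-th factor has valuation at least $M_i$, and all later factors have non-negative valuation. So we can choose $M_1,M_2,\dots$ successively to make the product $\equiv0$ at every $\psi_i$. This proves the criterion.

Choose $a_1,\dots,a_q\in k^n$ such that, for all $c\in C'$ and all $i,j$:

- $\ell_c^+(a_i)\ne0$;
- $\ell_c^+(a_i)\ne\ell(a_j)$, unless $i=j$ and $\ell_c^+=\ell$.

These are finitely many non-empty open conditions. Choose $A\in\mathrm{SL}_n(k)$ with $\ell\circ A=x_1$, and put
$$\phi_j=t^{-2}a_j+A(tx_1,\,t^{-1}x_2,\,x_3,\dots,x_n)\in\mathcal G .$$
Since $t^2\phi_i\equiv a_i$, we have
$$t^{2\deg\ell_c}\,(\ell\circ c\phi_i)\equiv\ell_c^+(a_i). \tag{4.1}$$
The criterion with $y=\ell$ shows that $1$ is apart from the tuple of all the $c\phi_i$.

Next fix $j$, and take $y=t^{-1}\bigl(\ell-t^{-2}\ell(a_j)\bigr)$. Then $y\circ\phi_j=x_1$. Also $y$ itself is large, since $t^3y\equiv-\ell(a_j)$. We check that $y\circ c\phi_i$ is large whenever $c\in C'$ and $(c,i)\ne(1,j)$.

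- If $\deg\ell_c\ge2$, this follows from (4.1).
- If $\deg\ell_c=1$, then $t^3(y\circ c\phi_i)\equiv\ell_c^+(a_i)-\ell(a_j)$. This is non-zero unless $i=j$ and $\ell_c^+=\ell$.
- In the remaining case $c\neq1$, so $\ell_c=\ell+b$ with $b\in k^*$. Then $y\circ c\phi_j=x_1+b/t$ is large.

So $\phi_j$ is apart from the tuple formed by $1$ and all these $c\phi_i$. Multiply on the left by $c_0\in C$. The entry $1$ becomes $c_0$, which may be replaced by $1$ by right multiplication. Since $c_0^{-1}C\subset C'$, we conclude that $c_0\phi_j$ is apart from all the other entries of the tuple in the statement. ∎

## 5. Proofs of the main theorems

Put $\Gamma=G*F_r$. We use the following standard consequences of the normal form in a free product. A non-trivial element of $F_r$ is not conjugate into $G$. Neither is a cyclically reduced element of syllable length at least $2$. If $\gamma^{-1}G\gamma\cap G\ne\{1\}$, then $\gamma\in G$.

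### 5.1. The two criteria for independence

An element of $G*F_m$ that is not conjugate into $G$ is conjugate either to a non-trivial element of $F_m$ or to a cyclically reduced element of length at least $2$.

*Words without constants.* If $F_m\to F_r$ is injective, then $\iota$ preserves both kinds of elements, so the words are independent. Otherwise $\iota$ kills a non-trivial element of $F_m$, and they are not independent.

*A single word $w$.* Write $Y=Y_1$. If $w=ucu^{-1}b$, then $\iota(Yb^{-1})$ is conjugate into $G$ while $Yb^{-1}$ is not. So $w$ is not independent.

Suppose that $w$ is not of this form. Multiplying $w$ on either side by a constant changes neither this assumption nor independence. We may thus assume that the normal form of $w$ begins and ends with a syllable in $F_r$. Strip off mutually inverse outer syllables to obtain a normal form $w=uw_0u^{-1}$ in which one of the following holds.

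- The word $w_0$ is a single syllable. This syllable lies in $F_r$, since $w$ is not conjugate into $G$.
- The word $w_0$ has length at least $3$, and the product of its last and first syllables, which lie in the same factor, is non-trivial.

In both cases, for $e\ne0$, the element $w^e=uw_0^eu^{-1}$ is not conjugate into $G$, and its normal form begins and ends in $F_r$. Therefore each product $w^{e_1}c_1\cdots w^{e_d}c_d$, with $e_i\ne0$ and $c_i\in G\setminus\{1\}$, is cyclically reduced of length at least $2$. So $w$ is independent.

### 5.2. Theorem C: (1)⇒(2)⇒(3)

Assume (1), and fix $g=(g_1,\dots,g_m)\in G^m$. An element of $\ker\iota$ must be conjugate into $G$, and is therefore trivial. So $H=\iota(G*F_m)$ is isomorphic to $G*F_m$. Hence there is a homomorphism
$$\pi\colon H\to G,\qquad \pi|_G=\mathrm{id},\quad\pi(w_i)=g_i .$$

*The group $G$ acts freely on $(\Gamma/H)\setminus\{H\}$.* Indeed, suppose that $c\gamma H=\gamma H$ with $c\in G\setminus\{1\}$. Then $\gamma^{-1}c\gamma\in H$. By independence, $\gamma^{-1}c\gamma=\eta^{-1}c'\eta$ for some $\eta\in H$ and $c'\in G$. Hence $\gamma\eta^{-1}\in G$, and $\gamma\in H$.

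Spell each $w_i$ as a product of letters from $G\cup\{X_1^{\pm1},\dots,X_r^{\pm1}\}$. Let $S\subset\Gamma$ be the finite set of terminal segments of these spellings, including $1$. Let $G\gamma_1H,\dots,G\gamma_qH$ be the distinct double cosets other than $H$ that meet $S$.

By freeness, each element of $G\gamma_jH$ is uniquely of the form $c\gamma_j\eta$, with $c\in G$ and $\eta\in H$. Let $C$ be the finite set of constants $c$ that occur in this way for elements of $S$. Choose $\phi_1,\dots,\phi_q$ by Lemma 4.1; if $q=0$ there is nothing to choose.

On the union of $H$ and these double cosets, define a map $\Theta$ to $\mathcal G$ by
$$\Theta(\eta)=\pi(\eta),\qquad\Theta(c\gamma_j\eta)=c\,\phi_j\,\pi(\eta).$$
It satisfies
$$\Theta(c\gamma\eta)=c\,\Theta(\gamma)\,\pi(\eta)\qquad(c\in G,\ \eta\in H). \tag{5.1}$$
By the choice of the $\phi_j$, it sends any tuple of elements of $S$ lying in distinct cosets $\gamma H$ to a separated tuple.

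For $1\le i\le r$, let $S_i=\{\gamma\in S:X_i\gamma\in S\}$. Choose one element of $S_i$ in each coset $\gamma H$ that meets $S_i$. As $\gamma$ runs over these representatives, the cosets $X_i\gamma H$ are also distinct. So both $(\Theta(\gamma))_\gamma$ and $(\Theta(X_i\gamma))_\gamma$ are separated. Corollary 3.5 gives $f_i\in\mathcal G$ with
$$f_i\,\Theta(\gamma)\sim\Theta(X_i\gamma) \tag{5.2}$$
for these representatives. By (5.1), and since right multiplication by $G$ preserves $\sim$, relation (5.2) holds for all $\gamma\in S_i$.

Let $f=(f_1,\dots,f_r)$. We claim that $\gamma(f)\sim\Theta(\gamma)$ for every terminal segment $\gamma$. This holds for $\gamma=1$. It is preserved when the next letter is added on the left:

- for a constant, use (5.1);
- for $X_i$, use (5.2);
- for $X_i^{-1}$, apply (5.2) to $X_i^{-1}\gamma\in S_i$.

In particular $w_i(f)\sim\Theta(w_i)=g_i$ for all $i$. The tuple $f$ defines a morphism on a dense open subset of $\mathbb A^1_k$, so Lemma 3.1(b) gives (2).

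Since $k$ is infinite, $0$ lies in the Zariski closure of $U(k)\setminus\{0\}$. Thus (2) implies (3). The same argument applies to the Euclidean topology. ∎

### 5.3. Theorem C: (3)⇒(1)

Let $\lambda(g)=\lim_{N\to\infty}(\deg g^N)^{1/N}$ be the first dynamical degree. It is invariant under conjugation. It is unbounded on $G$, since $(x_2,\,x_2^d-x_1,\,x_3,\dots,x_n)$ has dynamical degree $d$ for $d\ge2$.

Xie [Xie, §1.3] proved that, in a family of dominant rational self-maps of projective varieties over an integral noetherian base, the dynamical degrees are Zariski lower semicontinuous. Hence each set $\{g\in G:\lambda(g)\le R\}$ is a proper closed subset of $G$.

Suppose that (1) fails. Then some $\gamma\in G*F_m$ is not conjugate into $G$, while $\iota(\gamma)$ is conjugate to an element $c\in G$. The image of $\mathbf w$ lies in the closed set
$$Z=\{g\in G^m:\lambda(\gamma(g))\le\lambda(c)\}.$$
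It remains to show that $Z\neq G^m$.

Introduce a new variable $Y_0$ and put $w'=Y_0\gamma Y_0^{-1}$. No element $w'b^{-1}$ with $b\in G$ is conjugate into $G$. For $b=1$ this follows from the choice of $\gamma$. For $b\ne1$, the element is cyclically reduced of length $4$ in $(G*F_m)*\langle Y_0\rangle$.

By §5.1 and §5.2, the word $w'$ is dominant. So it has a value of dynamical degree greater than $\lambda(c)$. That value is conjugate to a value of $\gamma$, which shows that $Z\ne G^m$. ∎

### 5.4. Theorems A and B

A non-trivial element of $F_r$ generates a free group of rank one. So Theorem A follows from (1)⇒(2).

For Theorem B, let $c,d\in G\setminus\{1\}$ and put
$$w=X_1\,c\,(X_1^{-1}X_2)\,d\,X_2^{-1}.$$
Its image is the product of the conjugacy classes of $c$ and $d$. For $b\in G\setminus\{1\}$, the element $wb^{-1}$ is cyclically reduced of length $6$. The element $w$ itself is conjugate to the cyclically reduced element $c\,(X_1^{-1}X_2)\,d\,(X_2^{-1}X_1)$. So $w$ is independent by §5.1, and its image is dense.

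Every non-trivial normal subgroup contains such a product, and is therefore dense. ∎

## 6. The group Aut(𝔸ⁿ) and the monoid End(𝔸ⁿ)

For the full automorphism group, the Jacobian is the only obstruction.

**Proposition 6.1.** *Let $w\in F_r\setminus\{1\}$, and let $e\ge0$ be the greatest common divisor of its exponent sums. Every $g\in\mathrm{Aut}(\mathbb A^n_k)$ with $\operatorname{Jac}g\in\{\lambda^e:\lambda\in k^*\}$ is a limit of values of $w$, in the sense of Theorem C(2). The Zariski closure of the image of $w$ is $\mathrm{SAut}(\mathbb A^n_k)$ if $e=0$, and $\mathrm{Aut}(\mathbb A^n_k)$ otherwise.*

*Proof.* We use the notation of case (S). The relation $\sim$ and separation make sense in $\mathrm{Aut}(\mathbb A^n_K)$. Both are preserved by left multiplication by this group and by right multiplication by $\mathrm{Aut}(\mathbb A^n_k)$.

Conjugate words have the same image, so assume that $w=z_d\cdots z_1$ is cyclically reduced in the letters $X_i^{\pm1}$. Choose a homomorphism $\delta$ from $F_r$ to the diagonal matrices over $k$ with $\det\delta(w)=\operatorname{Jac}g$. Take a separated tuple $(\phi_0=1,\phi_1,\dots,\phi_{d-1})$ in $\mathcal G$. Put
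$$\alpha_j=\phi_j\,\delta(z_j\cdots z_1)\quad(0\le j<d),\qquad\alpha_d=g .$$
We seek $f\in\mathrm{Aut}(\mathbb A^n_K)^r$ with $z_j(f)\,\alpha_{j-1}\sim\alpha_j$ for all $j$. This will give $w(f)\sim g$.

For fixed $i$, the conditions on $f_i$ have the form $f_i\alpha\sim\beta$, where $\alpha$ and $\beta$ are among the $\alpha_j$ and $\operatorname{Jac}(\delta(X_i)\alpha)=\operatorname{Jac}\beta\in k^*$. Since $w$ is cyclically reduced, the sources $\alpha$ have distinct indices modulo $d$, and so do the targets $\beta$.

Multiply each pair $(\delta(X_i)\alpha,\beta)$ on the right by a diagonal matrix over $k$ that makes both Jacobians $1$. We obtain two separated tuples in $\mathcal G$. Corollary 3.5 gives $f_i'\in\mathcal G$ taking the first to the second, and $f_i=f_i'\,\delta(X_i)$ satisfies the conditions. This proves the first assertion.

If $e=0$, all values of $w$ have Jacobian $1$, and the closure is $\mathrm{SAut}(\mathbb A^n_k)$. If $e\ne0$, then for any $g$ the curve $\lambda\mapsto g\circ\mathrm{diag}(\lambda,1,\dots,1)$ has infinitely many points whose Jacobian is an $e$-th power. So the whole curve lies in the closure of the image. ∎

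Finally, the theorem of [AFY] holds in every dimension.

**Proposition 6.2.** *Let $n\ge1$, $d\ge1$ and $g\in\mathrm{End}(\mathbb A^n_k)$. There is a polynomial map $f$ over $k[t,t^{-1}]$ with $f^{\circ d}\equiv g$. Hence every non-empty positive word is dominant on $\mathrm{End}(\mathbb A^n_k)$, in the Zariski and Euclidean ind-topologies.*

*Proof.* Choose distinct $b_0=0,b_1,\dots,b_{d-1}\in k$, and polynomials $\chi^{(i)}\in k[T]$ with $\chi^{(i)}(b_j)=\delta_{ij}$. Put $\phi_j=x+(b_j/t,0,\dots,0)$ for $j<d$, and $\phi_d=g$. Fix $M>\max(1,\deg g)$ and, with the notation of (3.1), set
$$f=\sum_{i=0}^{d-1}\chi^{(i)}_M(tx_1)\cdot\bigl(\phi_{i+1}\circ\phi_i^{-1}\bigr).$$

Let $\psi$ be a polynomial map with $\psi\equiv\phi_j$ for some $j<d$. Then $\chi^{(i)}_M(t\psi_1)-\delta_{ij}$ has valuation at least $M$. The components of $\phi_{i+1}\phi_i^{-1}\psi$ have valuation greater than $-M$. Therefore
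$$f\psi\equiv\phi_{j+1}\phi_j^{-1}\psi\equiv\phi_{j+1}.$$
Starting from $\psi=x$ gives $f^{\circ d}\equiv g$. The image of a positive word of length $d$ contains all $d$-th iterates, so it is dense. ∎
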